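\documentclass[11pt,a4paper,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\dd}{\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\adj}{\mathop{\rm adj}\nolimits}
\newcommand{\pf}{\par\noindent{\it Proof:} }
\newcommand{\done}{\hfill$\square$\par\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
{\theoremstyle{definition}
\newtheorem{note}{Note}
}

\begin{document}

\par\noindent {\LARGE\bf
Classification of Analytic First Integrals\\ of Periodic Schr\"odinger Equations\\
with Power and General Nonlinearities
\par}

{\vspace{6mm}\par\noindent\hspace*{5mm}\parbox{115mm}{\small
We classify the analytic first integrals, local or nonlocal, of the equations
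$i\psi_t+\Delta\psi\pm|\psi|^\gamma\psi=0$, $\gamma\ne0$, on an arbitrary flat torus of
any dimension. Except for the one-dimensional cubic equation, every such integral
defined near the orbit of a spatially constant solution is a function of the mass,
the momentum and the energy. The same holds for all real analytic modular
nonlinearities other than the logarithmic ones. The proof combines Poincar\'e's method of
resonances with an algebraic construction of resonances of unbounded order
whose coefficients do not vanish.
}\par}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Nonlinear Schr\"odinger (NLS) equations govern wave envelopes in optics, in plasmas and
in Bose--Einstein condensates. With a real modular nonlinearity they conserve the mass,
the momentum and the energy. The one-dimensional cubic equation has infinitely many
further conserved quantities~\cite{ZakharovShabat,GrebertKappeler}. The other equations,
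such as the quintic one on a circle or the cubic one on a two-dimensional torus, are
usually called non-integrable. It is natural to ask whether they really have no hidden
conserved quantities, and hence no hidden Hamiltonian symmetries.

The point symmetries of NLS equations are well understood. Nikitin and
Popovych~\cite{NikitinPopovych} classified them for general autonomous nonlinearities.
Popovych, Ivanova and Eshraghi~\cite{PIE} treated power nonlinearities with potentials in
one space dimension, and named generalized symmetries, higher dimensions and general
nonlinearities as the next problems. The group classification was continued
in~\cite{PKE,KurujyibwamiPopovych}. One-dimensional systems of NLS type with higher
local conservation laws were classified by Mikhailov, Shabat and Yamilov~\cite{MSY}.
These methods rely on locality, so they do not detect quantities such as the spectral
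invariants of a Lax operator.

For a finite number of degrees of freedom, the standard tool against arbitrary analytic
integrals is due to Poincar\'e~\cite{Poincare}: each resonance with a non-zero coefficient
constrains the integral. Zakharov and Schulman~\cite{ZS1,ZS2} carried this idea over to
wave systems, and theirs is the closest earlier work. They showed that an integral with a
quadratic principal part forces each resonant amplitude to vanish unless the principal
part is itself conserved in the corresponding process. Dynamical signs of
non-integrability of periodic NLS equations are also known, for instance energy
exchange between modes~\cite{CKSTT,GrebertThomann}, and they coexist with invariant tori
of full dimension~\cite{BernierProcesi}. We are not aware of an earlier description of all
analytic first integrals of a non-integrable periodic NLS equation.

There is a reason why a test at the origin of any fixed order cannot give such a
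description. On the square torus the linear frequencies are integers, and for a polynomial
nonlinearity the resonant Birkhoff normal form provides an additional \emph{formal}
integral. One has to prove divergence for a given equation, with no generic coefficients
to vary. We do so in the following steps:
\begin{enumerate}
\item
Reduction to the leading Taylor term of an integral along the family of spatially
constant solutions, whose amplitude serves as Poincar\'e's parameter.
\item
Construction of resonances with non-zero coefficients for values of this parameter
that accumulate on a whole interval.
\item
Derivation and solution of the resulting classifying condition.
\end{enumerate}

In this paper we study the class
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+f(|\psi|^2)\psi=0,\qquad x\in\mathbb T,
\end{equation}
where $\mathbb T$ is a flat torus of dimension $d\ge1$ and $f$ is a real-valued analytic
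function on an open interval $\mathcal J\subset(0,\infty)$. The results and the first step
are given in Section~2. The second step is the main one. To a resonance we add pairs of
waves with equal wave vectors and opposite frequencies. They do not affect the frequency
balance, and the resonant coefficient becomes a rational function of their wave vectors.
In Section~3 we prove that this function is not zero by examining its poles at complex
wave vectors. In Section~4 we return to the lattice and solve the classifying condition.

Several tools are borrowed. The amplitude of a plane wave was used as a parameter by
Faou, Gauckler and Lubich~\cite{FGL}, who used it to avoid resonances. The recursion for
tree amplitudes is that of Berends and Giele~\cite{BerendsGiele}. Factorization at poles
is a standard device in tests of integrability of relativistic
models~\cite{Gabai,DoreyPolvara}. Lemma~\ref{irr} is in the spirit
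of~\cite{GlazerHendel}, and the convergence argument in Section~2 is an elementary
instance of~\cite{EakinHarris}. We prove the versions that we need.

\section{General Case}

Let $\Lambda$ be the lattice of those $k$ for which $e^{ik\cdot x}$ is defined on
$\mathbb T$, let $\langle\cdot\rangle$ be the mean value over $\mathbb T$, and let $W'=f$.
The mass, the momentum and the energy are
\[
M=\langle|\psi|^2\rangle,\qquad P=\langle\mathop{\rm Im}(\bar\psi\nabla\psi)\rangle,\qquad
E=\langle|\nabla\psi|^2-W(|\psi|^2)\rangle.
\]
Fix any $s>d/2$ with $s\ge1$ and regard $H^s=H^s(\mathbb T,\C)$ as a real Hilbert space.
An \emph{analytic first integral} on an open set $\mathcal U\subset H^s$ is a real-analytic
function $F\colon\mathcal U\to\C$ such that
\[
\dd F(\psi)\bigl[i\Delta\psi+if(|\psi|^2)\psi\bigr]=0
\quad\mbox{for all}\quad \psi\in\mathcal U\cap H^{s+2}.
\]
For $\rho\in\mathcal J$ let $\cO_\rho$ be the circle of constant functions
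$\sqrt\rho\,e^{i\theta}$. It contains the solution $\sqrt\rho\,e^{if(\rho)t}$.

\begin{theorem}\label{main}
Suppose that $\rho f'(\rho)$ is not constant and, if $d=1$, that $f''\not\equiv0$.
Let $\rho_*\in\mathcal J$ and let $F$ be an analytic first integral of~\eqref{nls} in a
neighborhood of $\cO_{\rho_*}$. Then
\[
F=\Phi(M,P,E)
\]
in a neighborhood of $\cO_{\rho_*}$, for an analytic function $\Phi$ of $d+2$ variables.
\end{theorem}

\begin{note}
The integral need not be local or invariant under any group, and its Taylor series may
begin at any order. The constant solution need not be small or linearly stable.
\end{note}

\begin{corollary}
The equation $i\psi_t+\Delta\psi\pm|\psi|^\gamma\psi=0$, $\gamma\in\mathbb R$, has an analytic first
integral near $\cO_{\rho_*}$ that is not a function of $M$, $P$, $E$ exactly in
Cases~1 and~2 of Table~1.
\end{corollary}

\begin{center}
Table 1. Results of classification for power nonlinearities.\\[1.5ex]
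\footnotesize\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|l|}
\hline
N & $d$, $\gamma$ & \hfill Analytic first integrals\hfill\null\\
\hline
0 & $\gamma\ne0$, $(d,\gamma)\ne(1,2)$ & only functions of $M$, $P$, $E$\\
\hline
1 & $d=1$, $\gamma=2$ & include the Zakharov--Shabat spectral invariants\\
2 & $\gamma=0$ & include $|\langle e^{-ik\cdot x}\psi\rangle|^2$, $k\in\Lambda$\\
\hline
\end{tabular}
\end{center}

Case~0 is Theorem~\ref{main}, and the extensions in Cases~1 and~2 are classical.

\begin{corollary}
Let $\gamma$ be a positive even integer and $(d,\gamma)\ne(1,2)$. If $F$ is an analytic
first integral on $H^s$, or on a ball of $H^s$ centered at $0$, then
$\dd F\wedge\dd M\wedge\dd P_1\wedge\dots\wedge\dd P_d\wedge\dd E=0$ on its whole domain.
\end{corollary}

\pf The domain is connected and contains $\cO_\rho$ for small $\rho$. Apply
Theorem~\ref{main} and analytic continuation.\done

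\begin{corollary}
Under the assumptions of Theorem~\ref{main} on $f$, every symmetry of~\eqref{nls} generated by an
analytic time-independent Hamiltonian near $\cO_{\rho_*}$ is, near $\cO_{\rho_*}$, a linear
combination of the generators of the phase rotation and of the space and time translations.
The coefficients are functions of $M$, $P$, $E$.
\end{corollary}

\pf The derivative of the Hamiltonian of such a symmetry along~\eqref{nls} is a constant.
This constant is zero because the solution $\sqrt{\rho_*}\,e^{if(\rho_*)t}$ is periodic.\done

From now on $f$ satisfies the assumptions of Theorem~\ref{main}. We treat $\psi^+=\psi$ and
$\psi^-=\bar\psi$ as independent and put $\psi^\pm=e^{\pm if(\rho)t}(\sqrt\rho+y^\pm)$. Then
\begin{equation}\label{sys}
\pm iy^\pm_t+\Delta y^\pm+\frac{\p U}{\p y^\mp}=0,\qquad
U=W(w)-f(\rho)w,
\end{equation}
where $w=(\sqrt\rho+y^+)(\sqrt\rho+y^-)$. Let $U^{(j)}$ be the $j$th differential of $U$ at
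$y=0$. It is invariant under the interchange of $y^+$ and $y^-$. Put $g=-\rho f'(\rho)$.
For $p=(k,\Omega)\in\C^{d+1}$ write $k^2=k\cdot k$, with the bilinear product. On the waves
$e^{i(k\cdot x-\Omega t)}$ the linear part of~\eqref{sys} acts as $-\cD(p)$, where
\[
\cD(p)=\begin{pmatrix}g&k^2+g+\Omega\\k^2+g-\Omega&g\end{pmatrix},\qquad
\chi(p):=\det\cD(p)=\Omega^2-k^2(k^2+2g).
\]
The rows correspond to $\p U/\p y^+$ and $\p U/\p y^-$. Let $\Sigma=\{\chi=0\}$, and let
$\Sigma^\circ$ be the part of $\Sigma$ where $k^2\ne0$ and $\Omega\ne0$. For $p\in\Sigma^\circ$
the kernel of $\cD(p)$ is spanned by the vector $e(p)$ below, and
\begin{equation}\label{adj}
e(p)=\frac12\begin{pmatrix}1+\Omega/k^2\\1-\Omega/k^2\end{pmatrix},\qquad
\adj\cD(p)=-2k^2\,e(p)\,e(-p)^{\sf T}.
\end{equation}
For all $p$ we have $\cD(-p)=\cD(p)^{\sf T}$.

Let $\DD\subset\C$ be a small disc with center in $\mathcal J$ on which $\sqrt\rho$ and $W$ are
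holomorphic and the following conditions hold:
\begin{itemize}
\item[(D1)] $g$ is bounded and injective, and $k^2+2g\ne0$ for all $k\in\Lambda$, including $k=0$;
\item[(D2)] if $f''\not\equiv0$, then $U^{(5)}\ne0$ and $U^{(6)}\ne0$ at every point.
\end{itemize}
Such discs exist arbitrarily close to $\rho_*$. Indeed, $g$ is not constant. Moreover,
if $U^{(j)}$ with $j\in\{5,6\}$ vanished for all $\rho$, then, by invariance under
$\psi^\pm\mapsto\lambda^{\pm1}\psi^\pm$, the function $W(\psi^+\psi^-)$ would be a
polynomial of degree less than~6, and $f''\equiv0$.

For $k\in\Lambda\setminus\{0\}$ choose a branch $\omega_k=|k|\sqrt{k^2+2g}$ on $\DD$ that depends only on
$|k|$ and is close to $k^2+g$ for large $k$. A \emph{mode} is a pair $\alpha=(k,\sigma)$ with
$k\in\Lambda\setminus\{0\}$ and $\sigma=\pm$. We put
\[
p_\alpha=(k_\alpha,\Omega_\alpha)=(k,\sigma\omega_k),\qquad -\alpha=(-k,-\sigma),\qquad
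\kappa_\alpha=k^2/\Omega_\alpha.
\]
Every trigonometric polynomial with zero mean has the form
\begin{equation}\label{coord}
y=\sum_\alpha z_\alpha\,e(p_\alpha)\,e^{ik_\alpha\cdot x}.
\end{equation}

We say that a first integral $F$ has \emph{charge} $\ell\in\mathbb Z$ if
$F(e^{i\theta}\psi)=e^{i\ell\theta}F(\psi)$ and $F$ extends holomorphically to a
neighborhood of the points $\psi^+=\psi^-=\sqrt\rho$, $\rho\in\DD$. Along~\eqref{sys} it satisfies
\begin{equation}\label{cons}
\bigl(\p_t+i\ell f(\rho)\bigr)F(\sqrt\rho+y)=0.
\end{equation}
This is an identity between Taylor series in $y$ with coefficients holomorphic in~$\rho$.
It therefore holds for all $\rho\in\DD$ and for formal solutions of~\eqref{sys}.

We say that $F$ has \emph{order at least $m$} if its differentials of orders less than $m$ vanish at
$y=0$ for all $\rho\in\DD$. Its Taylor term of degree $m$, evaluated on~\eqref{coord}, is
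denoted by $F_m$. It is a polynomial in infinitely many variables $z_\alpha$, and
identities for it are understood coefficientwise. By the charge condition the lower
differentials vanish on an open set of constants, so $\dd^mF$ vanishes whenever one of its
arguments is constant. Hence $F_m=0$ implies that $F$ has order at least $m+1$.

The integrals $P$ and $\cE=E+W(M)$ have order at least 2. The quadratic term of $\cE$ is
$\langle\nabla y^+\cdot\nabla y^-+\frac g2(y^++y^-)^2\rangle$, and substituting~\eqref{coord} gives
\[
P_2=\sum_kkI_k,\qquad \cE_2=\sum_k\omega_kI_k,\qquad
I_k:=\frac{\omega_k}{k^2}\,z_{(k,+)}z_{(-k,-)}.
\]

\begin{theorem}\label{lead}
If $F$ has charge $\ell$ and order at least $m\ge1$, then $F_m$ is a polynomial in $P_2$ and
$\cE_2$ with coefficients holomorphic in $\rho\in\DD$.
\end{theorem}

Theorem~\ref{lead} is proved in Sections~3 and~4. We first deduce the main result.

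\medskip\noindent{\it Proof of Theorem~\ref{main}:}
In a tubular neighborhood of $\cO_{\rho_*}$ expand $F(e^{i\theta}\psi)$ in a Fourier
series in $\theta$. The coefficients are analytic first integrals. They have a charge if
$\DD$ is close enough to $\rho_*$, so we may assume that $F$ has charge~$\ell$.

Let $\ell\ne0$ and let $F$ have order at least $m\ge0$. By Theorem~\ref{lead}, or trivially if $m=0$,
the term $F_m$ is constant along the linearized flow. The terms of degree $m$
in~\eqref{cons} give $\ell f(\rho)F_m=0$, so $F_m=0$. By induction the Taylor series of $F$
vanishes, and $F=0$.

Let $\ell=0$. Applying Theorem~\ref{lead} repeatedly, we find homogeneous polynomials
$\Phi_j(\rho;\cdot)$ of degree $j$, holomorphic in $\rho\in\DD$, such that for every $n$
\begin{equation}\label{formal}
F-\sum_{j=0}^n\Phi_j(M;P,\cE)\quad\mbox{has order at least}\quad 2n+1.
\end{equation}
It remains to prove convergence near $\rho_*$. Take a basis $k_1,\dots,k_d$ of $\Lambda$ and
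$k_0=jk_1$, with $j\ge2$ so large that the vectors $(k_i,k_i^2+g(\rho_*))$, $0\le i\le d$, are
linearly independent. Restrict all functions to
\[
\psi^+=u+\varepsilon\sum_i\zeta_ie^{ik_i\cdot x},\qquad
\psi^-=u+\varepsilon\sum_ie^{-ik_i\cdot x},\qquad u^2=\rho-\varepsilon^2\sum_i\zeta_i.
\]
Then $M=\rho$, and
\[
\eta:=\varepsilon^{-2}(P,\cE)=\sum_i(k_i,k_i^2+g)\,\zeta_i+O(\varepsilon)
\]
is holomorphic. So $(\rho,\varepsilon,\eta)$ are coordinates near $(\rho_*,0,0)$. In them
$F=\sum_j\varepsilon^jG_j(\rho,\eta)$, with $|G_j|\le C^{j+1}$ on a fixed polydisc. We may
assume that $\DD$ lies in the $\rho$-factor of this polydisc. By~\eqref{formal},
$G_{2j}=\Phi_j$ for $\rho\in\DD$. Thus $G_{2j}$ is a homogeneous polynomial of degree $j$ in
$\eta$ for all $\rho$, and $\Phi=\sum_jG_{2j}$ converges for small $\eta$, uniformly in $\rho$.
The difference $F-\Phi(M;P,\cE)$ is analytic on a connected neighborhood of the
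circles $\cO_\rho$ with $\rho$ between $\rho_*$ and the center of $\DD$. At the constant corresponding to
the center its Taylor series is zero, so it vanishes identically.\done

\section{Case of Complex Wave Vectors}

In this section $\rho\in\DD$ is fixed and the lattice is not used until
Lemma~\ref{lattice}. Since $g\ne0$, the polynomial $\chi$ is irreducible, and
$\Sigma^\circ$ is a connected manifold. It is invariant under $p\mapsto-p$ and under the
\emph{mirror map} $p=(k,\Omega)\mapsto\hat p=(k,-\Omega)$. For large $|k^2|$ we write
$\omega(k)=k^2\sqrt{1+2g/k^2}$.

A \emph{family} is a finite labelled collection of points of $\Sigma^\circ$, with repetitions
allowed. The sum of a subfamily $C$ is denoted by $p_C=(k_C,\Omega_C)$. A family $A$ is
\emph{free} if $p_C\notin\Sigma$ for all $C\subset A$ with $|C|\ge2$. As $0\in\Sigma$, a
non-empty subfamily of a free family has a non-zero sum. A family $A$ is \emph{balanced} if
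$p_A=0$. Its \emph{channels} are the subfamilies $C$ with $2\le|C|\le|A|-2$, taken up to
complement. It is \emph{nonsingular} if $p_C\notin\Sigma$ for every channel.

The \emph{amplitude} $T(A)$ of a nonsingular balanced family is a sum over all trees whose
leaves are labelled by $A$ and whose inner vertices have valence at least~3. To a leaf $p$ we
assign $e(p)$, and to a vertex of valence $j$ we assign $U^{(j)}$. To the inner edge that
cuts off $C$ we assign $\cD(p_C)^{-1}$, with the column index on the side of $C$. Then we contract
all indices. The result does not depend on the orientation of the edges because
$\cD(-p)=\cD(p)^{\sf T}$. It is unchanged when $k\mapsto-k$, or $\Omega\mapsto-\Omega$, is applied
to all members of $A$.

\begin{note}[factorization]\label{fact}
Let a balanced family $A$ depend holomorphically on parameters. Suppose that at some
point the only channels with sum in $\Sigma$ are $C_1,\dots,C_j$, and that any two of them
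differ by the exchange of one member for an identically equal one. Suppose that
$\delta=p_{C_1}\in\Sigma^\circ$ there and that $\chi(p_{C_1})\not\equiv0$ nearby. No tree contains
two of these channels. By~\eqref{adj}, the function $\chi(p_{C_1})T(A)$ is therefore
holomorphic at the point, with value
\[
-2j\,k_\delta^2\;T\bigl(C_1\cup\{-\delta\}\bigr)\;T\bigl((A\setminus C_1)\cup\{\delta\}\bigr).
\]
If both factors are non-zero, there are nearby nonsingular families with $T\ne0$.
\end{note}

\begin{lemma}\label{shift}
Let $p_1,\dots,p_j$, $j\ge1$, vary independently in Zariski dense subsets of $\Sigma^\circ$.
Let each $\varphi_i(p)$ be one of $\pm p$, $\pm\hat p$, $\pm(p+\hat p)$, $\pm(p-\hat p)$.
If $w+\sum_i\varphi_i(p_i)\in\Sigma$ identically for a fixed $w\in\C^{d+1}$, then $j=1$, $w=0$ and
$\varphi_1(p)$ is $\pm p$ or $\pm\hat p$.
\end{lemma}

\pf The maps $\pm(p\pm\hat p)$ cannot occur, since $\Sigma$ contains no hyperplane
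$\Omega={\rm const}$ and no line $k={\rm const}$. If $\Sigma+w\subset\Sigma$, then
$\chi(p+w)=\chi(p)$ by irreducibility. The cubic terms give $k_w=0$, and then $\Omega_w=0$.
Hence $w+\sum_{i\ge2}\varphi_i(p_i)=0$ identically, which forces $j=1$.\done

The tangent hyperplane to $\Sigma^\circ$ at $p$ is $\dd\Omega=v(p)\cdot\dd k$, where
$v(p)=2(k^2+g)k/\Omega$ is the group velocity. Let $Y_n$ be the variety of families of $n$
points with pairwise distinct velocities, and let $Y_n(c)$ be its subset where the sum equals
$c$. For $n\ge2$ the summation map $Y_n\to\C^{d+1}$ is a submersion, so $Y_n(c)$ is smooth.
Moreover, \emph{within $Y_n(c)$ any $n-2$ members can be varied independently}, since
the remaining two can compensate.

\begin{lemma}\label{irr}
For $n\ge6$ and every $c$ the variety $Y_n(c)$ is non-empty and irreducible.
\end{lemma}

\pf The summation maps of $Y_3$ and $Y_{n-3}$ are dominant, so there are $\Gamma\in Y_3$ and
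$\Gamma'\in Y_{n-3}$ with total sum $c$. Each member of $\Gamma$ can be varied with $p_\Gamma$
fixed, so all velocities can be made distinct. Thus $Y_n(c)\ne\varnothing$.

A dominant morphism of complex varieties is a topologically locally trivial fibration over
a non-empty Zariski open set~\cite{Verdier}. Let $Y_2\to\C^{d+1}$ be such a fibration outside a
hypersurface $\mathcal Z$. As $Y_2$ is irreducible, $\pi_1(\C^{d+1}\setminus\mathcal Z)$ acts
transitively on the components of a fiber. For generic $c$ the hypersurfaces $\mathcal Z$ and
$c-\mathcal Z$ have no common component. The fundamental group of the complement of each is
generated by meridians, and a meridian of one is contractible in the complement of the other.
So the fundamental group of the complement of their union maps onto the product of the two
groups. Consequently the manifold
$\{(\Gamma,\Gamma')\in Y_2\times Y_2\mid p_\Gamma+p_{\Gamma'}=c\}$ has a connected dense part,
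namely the part with $p_\Gamma\notin\mathcal Z\cup(c-\mathcal Z)$. Its Zariski open subset $Y_4(c)$ is therefore
irreducible or empty for generic $c$.

Now let $c$ be arbitrary and $n\ge6$. The map $Y_n(c)\to Y_{n-4}$ that forgets four members is a
submersion, so it is dominant on every component. Its generic fiber is Zariski open in $Y_4(c')$ with
$c'$ generic. Hence there is only one component.\done

We call a family $A$ \emph{$n$-active} if there is $\Gamma\in Y_n(-p_A)$ such that
$A\cup\Gamma$ is nonsingular and $T(A\cup\Gamma)\ne0$. The next lemma is the only place where
the one-dimensional cubic equation has to be excluded.

\begin{lemma}\label{base}
Put $n_0=5$ if $f''\not\equiv0$ and $n_0=4$ otherwise. Every family with at most one member is
$n_0$-active, and the empty family is also $(n_0+1)$-active.
\end{lemma}

\pf Let $A=\{q\}$ or $A=\varnothing$. In the latter case ignore the conditions involving $q$.
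Suppose that signs $\sigma_j$ and vectors $\xi_j\in\C^d$, $j=1,\dots,n_0$, satisfy
\begin{equation}\label{xi}
\begin{array}{l}
\sum_j\xi_j=0,\qquad \sum_j\sigma_j\xi_j^2=0,\qquad \xi_j^2\ne0,\qquad \xi_j\cdot k_q\ne0,\\[1ex]
\sigma_i\xi_i\ne\sigma_j\xi_j,\qquad
\sigma_i\xi_i^2+\sigma_j\xi_j^2\ne\pm(\xi_i+\xi_j)^2\qquad(i\ne j).
\end{array}
\end{equation}
By the implicit function theorem, for large $L$ there is $\Gamma\in Y_{n_0}(-p_A)$ with members
$p_j=(K_j,\sigma_j\omega(K_j))$, where $K_j=L\xi_j+O(1)$. We have $e(p_j)=e_{\sigma_j}+O(L^{-2})$,
where $e_+,e_-$ is the standard basis of $\C^2$.

Up to complement, each channel is $\{p_j,q\}$ or has a sum equal to $\pm(p_i+p_j)+O(1)$. In the
second case $\chi$ has exact order $L^4$ by~\eqref{xi}, and $\cD^{-1}=O(L^{-2})$. In the first case
$\chi=-4L^3\xi_j^2\,(\xi_j\cdot k_q)+O(L^2)$, so
\[
\cD(p_j+q)^{-1}=\frac{e_{\sigma_j}e_{-\sigma_j}^{\sf T}}{2L\,\xi_j\cdot k_q}+O(L^{-2}).
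\]
In particular $A\cup\Gamma$ is nonsingular for large $L$.

Let $f''\not\equiv0$. As $L\to\infty$, the amplitude tends to
\[
U^{(5)}(e_{\sigma_1},\dots,e_{\sigma_5})\quad\mbox{or}\quad U^{(6)}(e(q),e_{\sigma_1},\dots,e_{\sigma_5}),
\]
respectively. The signs can be chosen so that this limit is non-zero. In the first case this is (D2).
In the second case $U^{(6)}(e(q),\cdot)=0$ would imply $U^{(6)}(e(\hat q),\cdot)=0$ by symmetry, and
then $U^{(6)}=0$, because $e(q)$ and $e(\hat q)$ form a basis.

To satisfy~\eqref{xi}, take $\xi_j=x_ju$ with $x_j\in\C$ and a real vector $u$ with
$u\cdot k_q\ne0$. On the hyperplane $\sum x_j=0$ the form $\sum\sigma_jx_j^2$ has rank~4, since
$\sum\sigma_j\ne0$. The inequalities in~\eqref{xi} concern non-zero linear forms and non-zero
quadratic forms of rank at most~2. None of these vanishes identically on an irreducible quadric of
rank~4, so a generic point of the quadric is suitable.

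Let $f''\equiv0$. Then $d\ge2$ and $f'\ne0$. Choose real vectors $u_1,u_2$ with $|u_1|=|u_2|$,
$u_1\ne\pm u_2$ and $(u_1\cdot k_q)^2\ne(u_2\cdot k_q)^2$. Put
\[
\xi_{1,2}=u_0\pm u_1,\qquad \xi_{3,4}=-u_0\pm u_2,\qquad \sigma=(+,+,-,-).
\]
Conditions~\eqref{xi} hold for generic real $u_0$. We have $U^{(5)}=0$,
$U^{(4)}(e_+,e_+,e_-,e_-)=2f'$ and $U^{(3)}(e_+,e_-,e(q))=2f'\sqrt\rho$. So $T\to2f'$ if
$A=\varnothing$. If $A=\{q\}$, only the trees with a single inner edge $\{p_j,q\}$ contribute at
order $L^{-1}$. With $x_i=u_i\cdot k_q$ this gives
\[
LT\to2f'^2\sqrt\rho\sum_j\frac1{\xi_j\cdot k_q}
=2f'^2\sqrt\rho\left(\frac{2x_0}{x_0^2-x_1^2}-\frac{2x_0}{x_0^2-x_2^2}\right)\ne0.
\]

Finally, the velocities of the $p_j$ tend to infinity, so $\Gamma\cup\{q\}\in Y_{n_0+1}(0)$.
This proves the last assertion.\done

\begin{lemma}\label{active}
Every free family is $n$-active for all sufficiently large $n$.
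\end{lemma}

\pf We prove the following gluing rule. \emph{If $A=A_1\cup A_2$ is free, $|A_2|\le1$ and $A_i$ is
$n_i$-active with $n_i\ge4$, then $A$ is $(n_1+n_2-2)$-active.} Together with
Lemma~\ref{base} it allows us to add the members of a free family one at a time, and then to increase
$n$ by $n_0-2$ or by $n_0-1$. These two numbers are coprime, so the lemma follows.

The families $\Gamma_i$ that make $A_i$ active form a Zariski open set. Any one member of
$\Gamma_i$ can be varied, so its possible values contain a Zariski open subset of $\Sigma^\circ$.
We can therefore choose $\Gamma_1=\Gamma_1'\cup\{\delta\}$ and $\Gamma_2=\Gamma_2'\cup\{-\delta\}$.
The nearby triples $(\delta,\Gamma_1',\Gamma_2')$ form a connected manifold $\mathcal N$. On it
$\delta$ varies in an open set, and for fixed $\delta$ the families $\Gamma_1'$ and $\Gamma_2'$ vary
independently with fixed sums. Since $|\Gamma_i'|\ge3$, each of their members can be varied. At a generic point
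of $\mathcal N$ the members of $\Gamma_1'\cup\Gamma_2'$ thus have distinct velocities, and a channel $C$ of
$A\cup\Gamma_1'\cup\Gamma_2'$ has $p_C\in\Sigma$ only if this holds identically on $\mathcal N$.
Let $C$ be such a channel.

Suppose that $J=C\cap\Gamma_i'$ is neither empty nor all of $\Gamma_i'$. Passing to the complement,
we may assume $|\Gamma_i'\setminus J|\ge2$. Then the members of $J$ vary independently, and
Lemma~\ref{shift} gives $|J|=1$ and $p_{C\setminus J}\equiv0$. The family $C\setminus J$ cannot contain a proper
non-empty part of the other $\Gamma'$, since the sum of such a part varies with $\delta$ fixed. It cannot
contain all of it, since that sum is $\pm\delta+{\rm const}$. So $C\setminus J\subset A$, and it is empty
by freeness. This contradicts $|C|\ge2$.

Thus $C$ contains each $\Gamma_i'$ entirely or not at all. By freeness neither $C$ nor its complement lies in
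$A$. Up to complement, $C=\Gamma_2'\cup C_0$ with $C_0\subset A$, and
$p_C=\delta-p_{A_2}+p_{C_0}$. Lemma~\ref{shift} gives $p_{C_0}=p_{A_2}$. By freeness $C_0$ is empty if $A_2$ is
empty, and otherwise $C_0$ is a single copy of the member of $A_2$. On $Y_{n_1+n_2-2}(-p_A)$ the members of
$\Gamma_2'$ vary independently, so $\chi(p_C)\not\equiv0$ there by Lemma~\ref{shift}.
Note~\ref{fact} completes the proof.\done

We now turn to families that consist of mirror pairs.

\begin{lemma}\label{pairs}
Let $r\ge6$ and $c,w\in\C^{d+1}$. Suppose that a labelled subfamily $C\subset\Gamma\cup\hat\Gamma$ satisfies
$w+p_C\in\Sigma$ for all $\Gamma\in Y_r(c)$. Then there is
$C_0\in\{\varnothing,\Gamma,\hat\Gamma,\Gamma\cup\hat\Gamma\}$ such that either $C=C_0$, or $C$ differs from
$C_0$ by one member and $w+p_{C_0}=0$.
\end{lemma}

\pf The family $C$ can meet a pair $\{p_j,\hat p_j\}$ in four ways. At least two pairs are met in the same way. Let
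$C_0$ meet all pairs in that way. Then $p_{C_0}$ is constant on $Y_r(c)$, and the points $p_j$ for which $C$ and $C_0$
differ vary independently. Apply Lemma~\ref{shift} to $w+p_{C_0}+(p_C-p_{C_0})$.\done

\begin{lemma}\label{mirror}
Let $A$ be a free family with real wave vectors and $\Omega_A=0$. Suppose that it has a member $q$ with
$\hat q\notin A$ and $2k_q\ne k_A$. Then for every sufficiently large $r$ there is a family $\cK$ of $r$ mirror
pairs such that $A\cup\cK$ is balanced and nonsingular and $T(A\cup\cK)\ne0$.
\end{lemma}

\pf Put $u=k_A/2-k_q\ne0$. Let $K$ be a real vector in a half-space where $K\cdot u$ is large, and put
\[
p_0=(K,\omega(K)),\quad \tilde A=A\cup\{p_0,\hat p_0\},\quad
\delta=(-K-u,\omega(K+u)),\quad c=\delta-q.
\]
Then $c+\hat c+p_{\tilde A}=0$. For generic $K$ the family $\tilde A$ is free, by Lemma~\ref{shift}. We claim
that for generic $K$ also
\begin{equation}\label{only}
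c+p_C\in\Sigma,\ \ C\subset\tilde A\quad\Longrightarrow\quad C\mbox{ is a single copy of }q.
\end{equation}
By analyticity it suffices to consider those $C$ for which $c+p_C\in\Sigma$ identically in $K$.
\begin{itemize}
\item If $C\subset A$, then Lemma~\ref{shift} applied to $\delta+(p_C-q)$ gives $p_C=q$. By freeness $C$ is a copy of $q$.
\item If $C$ contains $p_0$ and $\hat p_0$, then $c+p_C=-\hat\delta+\hat q-p_{\tilde A\setminus C}$. In the same way
$\tilde A\setminus C\subset A$ is a copy of $\hat q$, which is excluded.
\item If $C$ contains exactly one of them, then $c+p_C$ has a constant wave vector. Its frequency
$\omega(K+u)\pm\omega(K)+{\rm const}$ is unbounded, which is impossible on $\Sigma$.
\end{itemize}

Fix such a $K$. By~\eqref{only} and the freeness of $\tilde A$, the families
\[
A_1=\{q,-\delta\},\qquad A_2=(\tilde A\setminus\{q\})\cup\{\delta\}
\]
are free. Their sums are $-c$ and $-\hat c$. For large $n$ both are $n$-active by Lemma~\ref{active}. The mirror map
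identifies $Y_n(c)$ with $Y_n(\hat c)$, and this variety is irreducible. So for generic $\Gamma\in Y_n(c)$ the families
$A_1\cup\Gamma$ and $A_2\cup\hat\Gamma$ are both nonsingular and both have non-zero amplitudes.

For generic $\Gamma$, Lemma~\ref{pairs} describes the channels of $\tilde A\cup\Gamma\cup\hat\Gamma$ with sum in
$\Sigma$. Here $w=p_C$ with $C\subset\tilde A$, and up to complement $C_0$ is $\varnothing$ or $\Gamma$. The case
$C_0=\varnothing$ gives no channels, since $\tilde A$ is free. In the case $C_0=\Gamma$, statement~\eqref{only}
excludes $c+p_C=0$ and leaves only the channels formed by $\Gamma$ and a copy of $q$. Their sum is $\delta$.
Now let $\Omega_\Gamma$ vary with $k_\Gamma$ fixed. The whole family remains balanced, and
$\chi(p_\Gamma+q)$ varies. Note~\ref{fact} gives the assertion with $r=n+1$.\done

\begin{lemma}\label{lattice}
Let finitely many families $A$ satisfy the assumptions of Lemma~\ref{mirror} and have the same sum $p_A$, with
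$k_A\in2\Lambda$. Let $\mathcal W\subset\C^{d+1}$ be finite. Then there is a family $\cK$ of mirror pairs whose
wave vectors lie in $\Lambda$ and have distinct lengths exceeding any given bound, such that:
\begin{itemize}
\item[\rm(a)] every $A\cup\cK$ is balanced and nonsingular, and $T(A\cup\cK)\ne0$;
\item[\rm(b)] if $w\in\mathcal W$, $C\subset\cK$ and $w+p_C\in\Sigma$, then $C=\varnothing$, or $C=\cK$, or
$|C|=1$ and $w=0$, or $|\cK\setminus C|=1$ and $w=p_A$.
\end{itemize}
\end{lemma}

\pf Take $r$ large and let the pairs be $(K_j,\pm\Omega_j)$, with $(K_1,\dots,K_r)$ in the affine space
$2\sum K_j=-k_A$. Consider the amplitude of one family $A\cup\cK$, the product of the functions $\chi(p_C)$ over its channels,
and the product of the functions $\chi(w+p_C)$ over all $(w,C)$ not listed in~(b). Each of these is invariant under
every substitution $\Omega_j\mapsto-\Omega_j$, so it is a rational function of the $K_j$ alone.

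The first two functions are not zero by Lemma~\ref{mirror}. For the third, restrict to $\cK=\Gamma\cup\hat\Gamma$ with
$\Gamma\in Y_r(c)$ and $c=(-k_A/2,\Theta)$. Choose $\Theta$ so that $w+c$ and $w+\hat c$ are not in $\Sigma$ for any
$w\in\mathcal W$. By Lemma~\ref{pairs} none of the factors vanishes identically on $Y_r(c)$, and by
Lemma~\ref{irr} neither does their product. The conditions on the lengths exclude a further proper algebraic subset. The
points with all $K_j\in\Lambda$ are Zariski dense in the affine space, so one of them satisfies all the requirements.\done

\section{Case of Lattice Wave Vectors}

Let $F$ be as in Theorem~\ref{lead}. We now let $\rho$ vary in $\DD$ and consider families of modes. Their sums $p_C$
are functions of $\rho$, and the sign $\equiv$ means equality for all $\rho$. The functions $\omega_k$ with distinct
$|k|$ are linearly independent, because as functions of $g$ they have distinct branch points. We use this in the following form.

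\begin{note}\label{indep}
Let $A$ be a family of modes in which modes of equal length $|k|$ have equal signs. If $\Omega_{A'}\equiv\Omega_A$,
then $|A'|\ge|A|$, and equality holds only if $A'$ and $A$ have the same lengths and signs, counted with multiplicity.
In particular, $\chi(p_A)\not\equiv0$ if $|A|\ge2$.
\end{note}

Fix $R>0$ and let $S$ be the finite set of modes with $|k|\le R$. Choose $h\in2\Lambda$ with $|h|>R$ so large that
$\omega_h$ and $\omega_{2h}$ are positive for real $\rho\in\DD$, and such that
\begin{equation}\label{h}
|jh+v|\ne|jh|\quad\mbox{for}\quad j=1,2,\quad v\in\Lambda,\quad 0<|v|\le6R.
\end{equation}
The last condition excludes only finitely many hyperplanes.

Let $Z$ be a family of two or three modes of $S$ with sign $+$ and with $k_Z\in2\Lambda$. We write $Z'\sim Z$ if $Z'$ has the same
lengths and signs as $Z$ and $k_{Z'}=k_Z$. For positive integers $a,b$ let $\cH$ consist of $a$ copies of $(h,+)$ and $b$
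copies of $(2h,-)$, and put
\[
\nu(\rho)=\Omega_{Z\cup\cH}=\Omega_Z+a\omega_h-b\omega_{2h}.
\]

\begin{lemma}\label{res}
For every real $\rho_1\in\DD$ outside a discrete set there is a sequence of triples $(a,b,\rho_0)$ with
$a,b\to\infty$, $\rho_0\to\rho_1$ and $\nu(\rho_0)=0$. For each triple there is a family $\cK$ of pairs of modes
$(K_j,+)$, $(K_j,-)$, with distinct lengths $|K_j|>2|h|$, that has the following properties.
\begin{itemize}
\item[\rm(a)] For every $Z'\sim Z$ the family $A'=Z'\cup\cH\cup\cK$ is balanced and nonsingular at $\rho_0$, and
$T(A')\ne0$ there. Let $N=|A'|$.
\item[\rm(b)] Let $B$ be a family of at most $m+2$ modes of $S$, and let $C\subset B\cup\cH\cup\cK$, $|C|<N$. If $\chi(p_C)$
vanishes at $\rho_0$ but not identically, then $C$ is one of the families $A'$ with one member removed.
\end{itemize}
\end{lemma}

\pf For $C'\subset B\cup\cH$, both $p_{C'}$ and $p_{C'}-p_{Z\cup\cH}$ have the form
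\[
\pm\bigl(a'p_{(h,+)}+b'p_{(2h,-)}\bigr)+w,\qquad a',b'\ge0,
\]
where $w$ belongs to a finite set of functions that does not depend on $a$ and $b$. The wave vector of this expression is
$\pm(a'+2b')h+O(1)$, while its frequency is $O(a'+b'+1)$. On $\Sigma$ the frequency grows quadratically with a real wave
vector. So the expression can lie on $\Sigma$ at some $\rho\in\DD$ only if $a'+b'$ is bounded, independently of $a$ and $b$.
This leaves finitely many expressions. Exclude the isolated zeros of their frequencies and of the values of $\chi$ on them.
For every remaining $\rho_0$ we obtain:
\begin{itemize}
\item[$(*)$] if $p_{C'}$ or $p_{C'}-p_{Z\cup\cH}$ lies on $\Sigma$, respectively vanishes, at $\rho_0$, then it does so identically.
\end{itemize}

Let $\rho_1$ be real and not excluded, and let $a,b\to\infty$ with $a/b\to(\omega_{2h}/\omega_h)(\rho_1)$. The ratio
$\omega_{2h}/\omega_h$ is not constant. Hence $\nu/b$ converges to a non-constant holomorphic function vanishing at
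$\rho_1$. By Hurwitz's theorem $\nu$ has zeros $\rho_0\to\rho_1$. They are eventually not excluded.

By $(*)$ and Note~\ref{indep}, each $Z'\cup\cH$ is free at $\rho_0$. For large $a,b$ it satisfies the assumptions of
Lemma~\ref{mirror} with $q=p_{(h,+)}$. Apply Lemma~\ref{lattice} to these families, with $\mathcal W$ the set of all
$p_{C'}(\rho_0)$. This gives $\cK$ and~(a).

Let $C$ be as in~(b) and put $C'=C\setminus\cK$. Lemma~\ref{lattice}(b) leaves four cases. If $C\cap\cK$ is empty, or if it has one
member and $p_{C'}(\rho_0)=0$, then $\chi(p_C)\equiv0$ by $(*)$, contrary to the assumption.

If $|\cK\setminus C|=1$, then $p_{C'}\equiv p_{Z\cup\cH}$ by $(*)$. Since $|C'|\le|Z\cup\cH|$, Note~\ref{indep} gives
$C'=Z'\cup\cH$ with $Z'\sim Z$, as required.

Finally let $\cK\subset C$, so that $|C'|<|Z\cup\cH|$. At $\rho_0$ we have $p_C=p_{C'}-p_{Z\cup\cH}$, so the right-hand side
lies on $\Sigma$ identically. It is not identically zero, by Note~\ref{indep}. Hence it equals $-p_\beta$ for a mode $\beta$.
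Then $C'\cup\{\beta\}$ has the same sum as $Z\cup\cH$, and therefore the same lengths and signs. If $\beta\in S$, it is of
the form $Z'\cup\cH$. Otherwise $C'$ consists of $|Z|$ modes of $S$ and all members of $\cH$ except one, say $\eta$. In that case
$|k_\beta|=|k_\eta|$ and $|k_\beta-k_\eta|\le6R$. By~\eqref{h} we get $\beta=\eta$, and again $C'\cup\{\beta\}=Z'\cup\cH$.\done

Introduce the derivation $X$ and the polynomials $\lambda_\beta$ by
\[
X=\sum_\alpha X_\alpha\frac\p{\p z_\alpha},\qquad X_\alpha=\kappa_\alpha\frac{\p F_m}{\p z_{-\alpha}},\qquad
\lambda_\beta=\frac{\p X_\beta}{\p z_\beta}\quad(\beta\notin S).
\]
Note that $\lambda_{-\beta}=-\lambda_\beta$. We say that an identity holds \emph{on $S$} if it holds after setting $z_\alpha=0$
for all $\alpha\notin S$. For a family $A$ we write $z^A=\prod_{\alpha\in A}z_\alpha$.

\begin{lemma}\label{cond}
For all but finitely many triples of Lemma~\ref{res}, the classifying condition
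\begin{equation}\label{class}
X\mathcal R_0+\mathcal R_0\sum_{\beta\in\cH\cup\cK}\lambda_\beta=0,\qquad
\mathcal R_0=\sum_{Z'\sim Z}c_{Z'}z^{Z'},
\end{equation}
holds on $S$ at $\rho=\rho_0$, with constants $c_{Z'}\ne0$. It remains true, with the same $\rho_0$, if either of the maps
$(k,\sigma)\mapsto(-k,\sigma)$ and $\alpha\mapsto-\alpha$ is applied to all of the families $Z'$, $\cH$, $\cK$.
\end{lemma}

\pf Let $B$ be any family of $|Z|+m-2$ modes of $S$. Put $\mathcal A=B\cup\cH\cup\cK$, so that $|\mathcal A|=N+m-2$.
To each labelled member of $\mathcal A$ assign a commuting variable $\zeta$ with $\zeta^2=0$. We construct a solution
of~\eqref{sys} of the form
\[
y=\sum_{\varnothing\ne C\subset\mathcal A}\zeta^C\,y_C(t)\,e^{i(k_C\cdot x-\Omega_Ct)},\qquad y_{\{\alpha\}}=e(p_\alpha),
\]
where the $y_C$ are polynomials in $t$ with coefficients meromorphic in $\rho$. For $|C|\ge2$ the equations are
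\[
\cD(k_C,\Omega_C+i\p_t)\,y_C=\mathbf j_C:=\sum U^{(n+1)}(\,\cdot\,,y_{C_1},\dots,y_{C_n}),
\]
where the sum is over the partitions of $C$ into $n\ge2$ blocks. We solve them recursively by setting
$y_C=\adj\cD(k_C,\Omega_C+i\p_t)\,v_C$, where
\[
\bigl(\chi(p_C)+2i\Omega_C\p_t-\p_t^2\bigr)v_C=\mathbf j_C.
\]
If $\chi(p_C)\not\equiv0$, there is a unique polynomial solution, and new poles can arise only at the zeros of $\chi(p_C)$.
If $\chi(p_C)\equiv0$, then $\Omega_C$ is either identically zero or nowhere zero. In this case we obtain a polynomial solution by
integrating in $t$, and no new poles arise.

By Lemma~\ref{res}(b), every $y_C$ with $|C|<N$ is thus holomorphic at $\rho_0$, unless $C\cup\{\beta\}=A'$ for some
mode $\beta$ and some $Z'\sim Z$. For such a $C$ the nonsingularity of $A'$ shows that $\mathbf j_C$ does not depend on $t$ and is
holomorphic at $\rho_0$. Unfolding the recursion into trees gives $e(p_\beta)^{\sf T}\mathbf j_C=T(A')$ at $\rho_0$. Furthermore
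$p_C=-p_\beta+(0,\nu)$, so $\chi(p_C)=\nu(\nu-2\Omega_\beta)$. By~\eqref{adj},
\begin{equation}\label{residue}
\lim_{\rho\to\rho_0}\nu\,y_C=\kappa_\beta\,T(A')\,e(p_{-\beta}).
\end{equation}

The coefficient of $\zeta^{\mathcal A}$ in $F(\sqrt\rho+y)$ is $e^{-i\Omega_{\mathcal A}t}\Pi(t)$, where
\[
\Pi=\sum\dd^nF\bigl[y_{C_1}e^{ik_{C_1}\cdot x},\dots,y_{C_n}e^{ik_{C_n}\cdot x}\bigr]
\]
and the sum is over the partitions of $\mathcal A$ into $n\ge m$ blocks. By~\eqref{cons},
$\Pi_t=i(\Omega_{\mathcal A}-\ell f)\Pi$. For each of the finitely many $B$, the identity $\Omega_{\mathcal A}\equiv\ell f$
holds for at most one pair $(a,b)$, and we discard these pairs. Since $\Pi$ is a polynomial in $t$, it follows that $\Pi=0$.

A block in such a partition has at most $N-1$ members. If it has $N-1$, then $n=m$ and all other blocks are single modes.
Multiply $\Pi=0$ by $\nu$ and let $\rho\to\rho_0$. Only the blocks described by~\eqref{residue} contribute. By the Leibniz rule
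the result is
\[
\Bigl(\prod_{\alpha\in\mathcal A}\frac\p{\p z_\alpha}\Bigr)X\mathcal R=0,\qquad
\mathcal R=\sum_{Z'\sim Z}\frac{T(A')}{A'!}\,z^{A'}=\mathcal R_0\,z^{\cH\cup\cK},
\]
where $A'!$ is the product of the factorials of the multiplicities in $A'$. This defines the constants $c_{Z'}$, and they are
non-zero by Lemma~\ref{res}(a). Since $B$ is arbitrary, $X\mathcal R$ contains no monomial equal to $z^{\cH\cup\cK}$ times a
monomial in the variables of $S$. The sum of these monomials is $z^{\cH\cup\cK}$ times the left-hand side of~\eqref{class}.

The two maps in the last assertion preserve $S$, $\chi$ and $T$, and hence properties~(a) and~(b). So the same proof applies
to the images.\done

\noindent{\it Proof of Theorem~\ref{lead}:}
If a holomorphic function on $\DD$ vanishes at the points $\rho_0$ of all the sequences in Lemma~\ref{res}, apart from finitely many terms of each,
then it vanishes at all the points $\rho_1$, and so identically. We use this with three choices of $Z$.

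\smallskip
1. Take $Z=\{\alpha,\alpha\}$ with $\alpha=(k,+)\in S$. By strict convexity of the ball, $Z'\sim Z$ implies $Z'=Z$.
Put $\lambda=\sum_{\beta\in\cH\cup\cK}\lambda_\beta$. Condition~\eqref{class} and its image under $\alpha\mapsto-\alpha$ read
\[
2X_\alpha=-\lambda z_\alpha,\qquad 2X_{-\alpha}=\lambda z_{-\alpha}.
\]
Hence $z_\alpha\,\p F_m/\p z_\alpha=z_{-\alpha}\,\p F_m/\p z_{-\alpha}$ on $S$ at $\rho_0$, and therefore for all $\rho$.
As $R$ is arbitrary, $F_m$ is a polynomial in the variables $I_k$. In particular it is zero for odd $m$.

Write $\p F_m/\p I_k=\phi_k+\phi'_k$, where $\phi_k$ is even in $k$ and $\phi'_k$ is odd in $k$. Then
$X_{(k,\sigma)}=(\sigma\phi_k+\phi'_k)z_{(k,\sigma)}$. The monomials $z^{Z'}$ contain only modes with sign $+$, so they are linearly
independent over the polynomials in the $I_k$. Thus~\eqref{class} splits into the equations
\begin{equation}\label{split}
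\sum_{(k,\sigma)\in Z'\cup\cH\cup\cK}(\sigma\phi_k+\phi'_k)=0,\qquad Z'\sim Z,
\end{equation}
valid on $S$ at $\rho_0$. They also hold with $\phi'_k$ replaced by $-\phi'_k$, by the reflection $k\mapsto-k$.

\smallskip
2. For $Z=\{(k,+),(k,+)\}$ add~\eqref{split} to its reflection. The contributions of the mirror pairs cancel, and at $\rho_0$ we obtain
\[
2\phi_k+a\phi_h-b\phi_{2h}=0,\qquad 2\omega_k+a\omega_h-b\omega_{2h}=0.
\]
Divide by $b$ and pass to the limit. This gives $\phi_h/\omega_h=\phi_{2h}/\omega_{2h}$ on $S$ at $\rho_1$, and hence for all
$\rho$. The two equations then give $\phi_k/\omega_k=\phi_h/\omega_h$ on $S$ at $\rho_0$, and hence for all $\rho$. The vector $h$ is the same
for all $|k|\le R$, and $R$ is arbitrary. So $\phi_k=\mu\,\omega_k$ for a polynomial $\mu$ that does not depend on $k$.

\smallskip
3. For non-zero $k$, $l$ and $k+l$ take $R$ large and
\[
Z=\{(k,+),(l,+),(-k-l,+)\},\qquad Z'=\{(-k,+),(-l,+),(k+l,+)\}.
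\]
Then $Z'\sim Z$. The difference of the two equations~\eqref{split} is $\phi'_k+\phi'_l-\phi'_{k+l}=0$. This identity
extends to all $\rho$ and all variables. Since $\phi'_k$ is odd, it follows that $\phi'_k=\mu'\cdot k$ for a vector $\mu'$ of polynomials.

\smallskip
We have shown that $\p F_m/\p I_k=\mu\,\omega_k+\mu'\cdot k$ for all $k$. So $F_m$ is invariant under all finitely supported translations of
the variables $I_k$ that preserve $P_2$ and $\cE_2$. Let $k_1,\dots,k_d$ be a basis of $\Lambda$. For every $\rho\in\DD$ the linear forms
$P_2,\cE_2$ are coordinates on the subspace of the variables $I_{k_1},\dots,I_{k_d},I_{-k_1}$, because $\omega_{k_1}\ne0$. Restricting $F_m$ to this
subspace expresses it as a polynomial in $P_2$ and $\cE_2$ with holomorphic coefficients.\done

This completes the proof of Theorem~\ref{main}.

\section{Conclusion}

Among the nonlinear equations with power nonlinearities, the one-dimensional cubic equation is the only one that has, near a
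constant solution on a torus, an analytic conserved quantity other than a function of the mass, the momentum and the energy. Any structure that would supply
further analytic integrals there, such as analytic action-angle variables or a Lax operator with additional analytic spectral invariants,
is therefore absent in all the other cases. The critical power $\gamma=4/d$, which is distinguished in the group classification,
gives no extension on a torus.

Three questions are not settled here. The first concerns the nonlinearities $f=c_1\ln\rho+c_0$ with $c_1\ne0$. For them the frequencies
$\omega_k$ do not depend on $\rho$, so another family of solutions is needed to supply the parameter. The second concerns the
equations with $x$-dependent potentials considered in~\cite{PIE}, for which wave vectors are not conserved in interactions. The third is the
classification of nonlocal symmetries that are not Hamiltonian.

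The method may also be useful for other dispersive equations. It requires a family of homogeneous solutions with a varying algebraic dispersion
relation and with a mirror symmetry. The nonlinearity then enters the construction of resonances only through the amplitudes of low order in Lemma~\ref{base}.

\end{document}
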